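\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\mf}{\operatorname{MF-rank}}
\newcommand{\mcm}{\operatorname{MCM-rank}}
\newcommand{\hh}{\mathbf h}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
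\newcommand{\fp}{\mathfrak p}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Lower bounds for matrix factorizations of arbitrary polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In characteristic $p$, we prove that the rank of a matrix factorization of any form of fixed degree grows exponentially with the codimension of the singular locus, and we prove a superpolynomial bound over every regular local ring. We also obtain the sharp Buchweitz-Greuel-Schreyer bound for generic forms of strength $s$ in an explicit number of variables, which is quadratic in $s$ in characteristic $p$. In all characteristics, we bound the ranks of Ulrich modules by an exponential whose base is independent of the degree.
\end{abstract}

\maketitle

\section{Introduction}

The following problem goes back to \cite[Conjecture A]{bgs}.

\begin{conj}[Buchweitz-Greuel-Schreyer]\label{conj:main}
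Let $f$ be a nonzero element of a regular local ring $P$ whose residue field is algebraically closed. Write $c(f)$ for the codimension in $\operatorname{Spec}P$ of the singular locus of $P/f$, and set $e(f):=\lfloor (c(f)-3)/2\rfloor$. Then every nonfree maximal Cohen-Macaulay $P/f$-module has rank at least $2^{e(f)}$.
\end{conj}

A \defi{matrix factorization} of $f$ of \defi{rank} $r\geq 1$ consists of $r\times r$ matrices $\phi,\psi$ with $\phi\psi=\psi\phi=f\cdot\operatorname{id}$. It is \defi{reduced} if its entries lie in the maximal ideal. The maximal Cohen-Macaulay (MCM) modules with no free summand are the modules $\coker\phi$ for reduced $(\phi,\psi)$ \cite{eisenbud}, and the conjecture predicts that $r\geq 2^{e(f)+1}$. For a form $f\in S=k[z_0,\dots,z_n]$, with $k$ algebraically closed, we measure $c(f)$ in $\mathbb A^{n+1}$. We write $\mf(f)$ and $\mcm(f)$ for the least values of $r$ and of $\rank\coker\phi$ among reduced graded factorizations.

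Quadrics satisfy the conjecture \cite{knorrer,beh}. Erman proved it for a generic form $\sum_{i=0}^s g_ih_i$ of given degree and strength \cite[Theorems 1.2 and 1.4]{erman}. His proof uses ultraproducts and gives no bound on the number of variables that such a form needs. For arbitrary $f$ and arbitrary MCM modules, the best bound that we know of is Bruns's \cite{bruns}, which is linear in $c(f)$.

Our first result requires no genericity.

\begin{thm}\label{thm:main}
Let $r$ be the rank of a reduced matrix factorization of a nonzero element $f$ of a regular local ring $P$ of characteristic $p>0$.
\begin{enumerate}[\rm (a)]
\item We have $2r\geq p^{\sqrt{c(f)}/(2p+2)}$.
\item Suppose that $P$ is the local ring of $S$ at the origin, that $f$ is a form of degree $d$, and that $q\geq d$ is a power of $p$. Then $2r\geq 2^{c(f)/(2q)}$.
\end{enumerate}
\end{thm}

For an irreducible form, (b) gives $\mcm(f)\geq \frac{1}{2d}\,2^{e(f)/(pd)}$. So for fixed $p$ and $d$, the exponential growth predicted by Conjecture~\ref{conj:main} holds for every form, though with a smaller base.

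Part (a) also yields the sharp bound for an explicit class of forms. The following locus takes the place of Erman's secondary strength.

\begin{defn}
For a form $f$ and $s\geq 1$, let $\Sigma_s(f)\subseteq\mathbb A^{n+1}$ be the set of singular points of $V(f)$ at which the Hessian matrix has rank at most $2s$. Set $N(d,s):=2^s+1$ in characteristic $0$. In characteristic $p$, set
\[
N(d,s):=\min\left\{2^s+1,\ \left\lceil \bigl((2p+2)\log_p(2^sd)\bigr)^2\right\rceil\right\}.
\]
\end{defn}

\begin{thm}\label{thm:sharp}
Fix $d\geq2$ and $s\geq1$, and let $f\in S$ be a nonzero form of degree $d$.
\begin{enumerate}[\rm (a)]
\item If $\codim\Sigma_s(f)\geq N(d,s)$, then $\mf(f)\geq2^s$ and $\mcm(f)\geq2^{s-1}$.
\item Let $f=\sum_{i=0}^s g_ih_i$, where the $g_i,h_i$ are general forms of prescribed positive degrees. If $n+1\geq\max\{2s+2,N(d,s)\}$, then $\mf(f)=2^s$ and $\mcm(f)=2^{s-1}\geq 2^{e(f)}$.
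\end{enumerate}
\end{thm}

This makes Erman's theorems effective; see Remark~\ref{rmk:erman}. For fixed $p$ and $d$, only $O(s^2)$ variables are needed.

Our last result includes characteristic $0$. Recall that $\coker\phi$ is an \defi{Ulrich module} if $\phi$ is a matrix of linear forms.

\begin{thm}\label{thm:any}
Let $f\in S$ be an irreducible form of degree $d\geq 2$, and let $(\phi\colon F\to G,\psi)$ be a reduced graded matrix factorization of $f$ of rank $r$, with $\phi$ of degree $0$.
\begin{enumerate}[\rm (a)]
\item If $\coker\phi$ is an Ulrich module, then its rank is at least $\frac12 d^{-7/6}(9/8)^{c(f)}$.
\item If the multisets of generator degrees of $F$ and $G$ differ modulo $d$, then $2r\geq 2^{c(f)/(16d)}$.
\item If $\operatorname{char}k\neq2,3$ and $f$ is a general cubic or the Fermat cubic, then $4r^2\geq(4/3)^{\lfloor (n+1)/3\rfloor}$.
\end{enumerate}
\end{thm}

For Ulrich bundles on smooth hypersurfaces in characteristic $0$, Lopez, Raychaudhury and Takahashi proved a linear bound \cite{lrt}, improving on \cite{bes}. Dhillon, Ramanathan and Visscher then showed that the rank is divisible by $\prod_{l\mid d}l^{\lfloor e(f)/(l-1)\rfloor}$, where $l$ runs over primes \cite{drv}. This settles the Ulrich case for even $d$, and it is stronger than (a) when $d$ has a small prime factor. On the other hand, (a) has the larger growth rate for every prime $d\geq13$. It also remains exponential when $d$ grows polynomially with $n$, where the product can equal $1$.

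We do not prove Conjecture~\ref{conj:main} itself. The questions at the end of the paper describe what is missing.

\medskip

The idea is to estimate the homology of a tensor power in two ways, as in Walker's proof of the Total Rank Conjecture \cite{walker}. The closest precedent is VandeBogert's theorem that a differential module with a free flag and nonzero finite length homology, over an $N$-dimensional regular local ring of characteristic $2$, has rank at least $2^N$ \cite{vandebogert}. He bounds the homology of the tensor square from below by relating a Tate construction to Frobenius. Our Proposition~\ref{prop:lower} is a variant of that step for all powers of all primes. (An odd-primary bound for group actions, joint with Walker, is announced in \cite{vandebogert}.) His upper bound uses the flag, and we have no flag on the endomorphism complex of a matrix factorization.

Our main new ingredient is Proposition~\ref{prop:upper}, an upper bound that needs no flag. It loses a factor that does not depend on the tensor exponent, so a high enough power overcomes the loss. Its proof uses a blow-up in the manner of proofs of the Brian\c{c}on-Skoda theorem \cite{lt,mmrs}. Parts (a) and (b) of Theorem~\ref{thm:any} replace Frobenius by a twisted form of the cyclic Adams operations of \cite{bmtw}.

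\section{Notation}\label{sec:notation}

The field $k$ is always algebraically closed. A \defi{complex} is $\ZZ/2$-graded. A \defi{bounded complex} is $\ZZ$-graded, and is regarded as a complex by parity. Tensor products, and permutations of tensor factors, follow the Koszul sign rule. We write $\ell$ for length and $\hh(X):=\ell(H(X))$ for the total length of the homology of $X$. The Koszul complex on $b=(b_1,\dots,b_m)$ is $K(b)$.

We view a matrix factorization of rank $r$ as the module $E=G\oplus F$, with $G$ even and $F$ odd, together with the odd map $\delta=\phi+\psi$. Thus $\delta^2=f$; here we allow $f=0$. Then
\[
A:=\End(E)=E\otimes E^\vee,\qquad \partial a:=\delta a-(-1)^{|a|}a\delta
\]
is a free complex of rank $4r^2$. The identity $1\in A$ is an even cycle and is part of a basis. We set
\[
J:=\{g : g\cdot 1\in\partial A\}.
\]
The elements of $J$ act null-homotopically on $E$, and hence on any tensor product that has $E$ as a factor. The formation of $J$ commutes with flat base change.

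Over a local ring, $E$ is the direct sum of a reduced factorization (possibly zero) and copies of $(1,f)$ and $(f,1)$, and $J$ is proper exactly when the reduced summand is nonzero. In particular, $f\in\fp^2P_\fp$ for every prime $\fp\supseteq J$. So for $f\neq0$, the set $V(J)$ lies in the singular locus of $P/f$.

In a graded factorization of a form of degree $d$, we let $\phi$ have degree $0$ and $\psi$ have degree $d$. If $f$ is irreducible, then $\det\phi$ is a scalar multiple of $f^\rho$, where $\rho=\rank\coker\phi$, and $\coker\psi$ has rank $r-\rho$. Comparing degrees shows that a reduced factorization satisfies
\begin{equation}\label{eqn:rho}
r\leq d\rho,
\end{equation}
with equality in the Ulrich case.

In characteristic $p$, we write $I^{[q]}$ for the ideal generated by the $q$-th powers of the elements of $I$, where $q$ is a power of $p$. Frobenius is flat on a regular local ring $P$ \cite{kunz}. Hence $I\mapsto I^{[q]}$ commutes with colons and finite intersections, and $\ell(P/I^{[q]})=q^{\dim P}\ell(P/I)$.

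\section{Basics on tensor powers}\label{sec:basics}

\begin{lemma}\label{lem:basic}
Let $X$ be a free complex of finite rank over a noetherian ring.
\begin{enumerate}[\rm (a)]
\item If $U$ is an exact bounded complex, then $X\otimes U$ is exact. Thus $U\mapsto H(X\otimes U)$ is a functor on the bounded derived category.
\item If $b_1,\dots,b_m$ act null-homotopically on $X$, then $2^m\,\hh(X)\leq\rank(X)\,\hh(K(b))$.
\end{enumerate}
\end{lemma}

\begin{proof}
A bounded complex $U$, with cycles $Z_i$ and boundaries $B_i$, has a finite filtration whose quotients are the modules $H_i(U)$ and the contractible complexes $U_i/Z_i\to B_{i-1}$. Tensoring with $X$ gives $\hh(X\otimes U)\leq\rank(X)\,\hh(U)$, which implies (a).

In (b), the complex $X\otimes K(b)$ is obtained from $X$ by taking $m$ successive cones of null-homotopic endomorphisms. So $\hh(X\otimes K(b))=2^m\hh(X)$, and we apply the same inequality.
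\end{proof}

\begin{lemma}\label{lem:restrict}
Let $E$ be a matrix factorization of a form $f$ of degree $d\geq 2$, and let $c=c(f)$. Then $J$ contains $f$ and its partial derivatives. Moreover, there are a $c$-dimensional linear subspace $V\subseteq\mathbb A^{n+1}$ and forms $b_1,\dots,b_c$ on $V$ that act null-homotopically on $E|_V$ and satisfy $\hh(K(b))=d^c$.
\end{lemma}

\begin{proof}
We have $\delta\phi+\phi\delta=f$. Differentiating $\delta^2=f$ gives $\delta\delta_i+\delta_i\delta=\partial f/\partial z_i$, where $\delta_i=\partial\delta/\partial z_i$. A general $V$ meets the singular locus only at the origin. On $V$, these forms therefore generate an ideal of finite colength. Since they have degree at most $d$, that ideal contains a regular sequence of $c$ forms of degree $d$.
\end{proof}

For the rest of this section, $P=k[[x_1,\dots,x_N]]$ with $N\geq1$ and $\operatorname{char}k=p>0$, and $E$ is a matrix factorization of rank $r$ over $P$ such that $0<\ell(P/J)<\infty$.

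\begin{prop}\label{prop:lower}
If $q=p^\nu$ with $\nu\geq1$, then $\hh(A^{\otimes q})\geq q^N\ell(P/J)$.
\end{prop}

\begin{proof}
\emph{Step 1: maps to a Koszul complex.} The class of $1$ generates a copy of $P/J$ in $C:=A_{\rm even}/\partial A_{\rm odd}$. By Artin-Rees, this copy injects into $C\otimes R$, where $R=P/(x_1^a,\dots,x_N^a)$ and $a\gg0$. Since $R$ is Artinian Gorenstein, $C\otimes R$ embeds in some $R^w$. This gives even chain maps $\bar\theta_1,\dots,\bar\theta_w\colon A\to R$. If $c_j\in P$ lifts $\bar\theta_j(1)$, then
\begin{equation}\label{eqn:colon}
J=\bigcap_j\,(x_1^a,\dots,x_N^a):c_j,\qquad\text{and so}\qquad J^{[q]}=\bigcap_j\,(x_1^{qa},\dots,x_N^{qa}):c_j^q.
\end{equation}

Let $K=K(x_1^a,\dots,x_N^a)$. By Lemma~\ref{lem:basic}(a), the surjection $\Hom(A,K)\to\Hom(A,R)$ is a quasi-isomorphism. So $\bar\theta_j$ lifts to an even chain map $\theta_j\colon A\to K$. The cycle $\theta_j(1)-c_j$ maps to zero in $R$, and hence equals $\partial u$ for some odd $u\in K$. Choose an odd $P$-linear map $\eta\colon A\to K$ with $\eta(1)=u$. After subtracting $\partial\eta+\eta\partial$ from $\theta_j$, we have $\theta_j(1)=c_j\in K_0$.

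\emph{Step 2: a group action.} Index the $q$ tensor factors by $\Gamma=(\ZZ/p)^\nu$, which permutes them by translation. As in Carlson's theory of rank varieties \cite{carlson}, let
\[
y=\sum_{i=1}^\nu\lambda_i(\gamma_i-1)\in k\Gamma,
\]
where the $\gamma_i$ are a basis of $\Gamma$ and the $\lambda_i\in k$ are linearly independent over $\mathbb F_p$. Then $y^p=0$. For a proper subgroup $\Gamma'$, the algebra $k[\Gamma/\Gamma']$ has the form $k[t_1,\dots,t_m]/(t_1^p,\dots,t_m^p)$ with $m\geq1$. The coefficient of $t_1$ in the image of $y$ is a nontrivial $\mathbb F_p$-combination of the $\lambda_i$, so it is nonzero. We may therefore use $y$ in place of the generator $t_1$. This shows that $k[\Gamma/\Gamma']$ is free over $k[y]/(y^p)$.

The complex $K^{\otimes q}$ is the exterior algebra on elements $e_{i,\gamma}$, for $1\leq i\leq N$ and $\gamma\in\Gamma$, with $\partial e_{i,\gamma}=x_i^a$. Its monomials are $x^\alpha\prod_i\prod_{\gamma\in S_i}e_{i,\gamma}$ for subsets $S_i\subseteq\Gamma$. Both $\partial$ and $\Gamma$ preserve each number $\alpha_i+a|S_i|$. Let $L$ be the finite-dimensional quotient complex whose basis consists of the monomials with $\alpha_i+a|S_i|<qa$ for all $i$.

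The subcomplex $L_0=P/(x_1^{qa},\dots,x_N^{qa})$ has trivial $\Gamma$-action. For any other basis monomial, some $S_i$ is nonempty and is not all of $\Gamma$. The line spanned by that monomial thus has a proper stabilizer $\Gamma'$, and $\Gamma'$ acts trivially on the line because it is a $p$-group. So every term of $L/L_0$ is free over $k[y]/(y^p)$.

\emph{Step 3: counting.} For a complex $U$ with a $\Gamma$-action, let $T_m(U)$ be the total complex of
\[
U\xrightarrow{\ y\ }U\xrightarrow{\ y^{p-1}\ }U\xrightarrow{\ y\ }\cdots\longrightarrow U\qquad(m\text{ copies}).
\]
The functor $T_m$ is exact, and $\hh(T_mU)\leq m\,\hh(U)$. For a free $k[y]/(y^p)$-module, the displayed sequence is exact except at its two ends. Filtering by exterior degree gives $\hh(T_m(L/L_0))\leq2\dim_kL$. Hence the kernel of $L_0^{\oplus m}=H(T_mL_0)\to H(T_mL)$ has length at most $2\dim_kL$.

Now consider the $\Gamma$-equivariant chain maps
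\[
P\longrightarrow A^{\otimes q}\longrightarrow L^{\oplus w},
\]
given by $1\mapsto 1^{\otimes q}$ and by the $\theta_j^{\otimes q}$. The composite sends $1$ to $(c_j^q)_j\in L_0^{\oplus w}$. By \eqref{eqn:colon}, its image has length $\ell(P/J^{[q]})=q^N\ell(P/J)$. The induced map $P^{\oplus m}=H(T_mP)\to H(T_mL^{\oplus w})$ factors through $H(T_mA^{\otimes q})$, so
\[
m\,q^N\ell(P/J)-2w\dim_kL\ \leq\ \hh(T_mA^{\otimes q})\ \leq\ m\,\hh(A^{\otimes q}).
\]
Divide by $m$ and let $m\to\infty$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $t\geq1$, and let $Q\geq 1$ be a power of $p$ with $tQ\geq N$. Then for all $q\geq1$,
\[
\hh(A^{\otimes q})\leq(4r^2)^{q+t-1}\,Q^N\,\ell(P/J).
\]
\end{prop}

\begin{proof}
Let $B=\partial A_{\rm odd}$, which is generated by $m:=2r^2$ elements. For $0\leq j\leq t$, let $W_j\subseteq A^{\otimes t}$ be the image of $B^{\otimes j}\otimes(P\cdot1)^{\otimes(t-j)}$. Define
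\[
\fa:=\{g\in P: g\cdot1^{\otimes t}\in W_t\}.
\]

\emph{Step 1: $\fa$ has small colength.} The module $W_j$ is generated by $m^j$ elements, and $JW_j\subseteq W_{j+1}$ for $j<t$. So $(W_j+\dots+W_t)/(W_{j+1}+\dots+W_t)$ has length at most $m^j\ell(P/J)$. Since $P/\fa$ embeds in $(W_0+\dots+W_t)/W_t$, we obtain
\begin{equation}\label{eqn:colength}
\ell(P/\fa)\leq t\,m^{t-1}\ell(P/J)\leq(4r^2)^{t-1}\ell(P/J).
\end{equation}

\emph{Step 2: a blow-up.} Let $\beta\colon A_{\rm odd}\to A_{\rm even}$ be the differential, and let $\beta'$ be the matrix obtained from $\beta$ by adding $1\in A_{\rm even}$ as a column. These matrices have the same rank $\tau$, because $J\neq0$. Let $Y\to\operatorname{Spec}P$ be the blow-up of the product of their ideals of $\tau\times\tau$ minors. Locally on $Y$, each of the two ideals is generated by a single minor. By Cramer's rule, the columns of that minor are a basis for the image of the matrix. So the images $\cB\subseteq\cB'$ of $\beta$ and $\beta'$ on $Y$ are vector bundles of rank $\tau$.

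The quotient $\cB'/\cB$ is generated by $1$, so it equals $\cO_Y/\cJ$, where $\cJ$ is its Fitting ideal. This ideal is invertible, as it is locally generated by the determinant $\xi$ of $\cB\to\cB'$.

We claim that $\fa\cO_Y\subseteq\cJ^t$. Locally, lift $\cB'\to\cO_Y/(\xi)$ to $\mu\colon\cB'\to\cO_Y$. Then $\mu(\cB)\subseteq(\xi)$ and $\mu(1)\equiv1\bmod\xi$. The map $\cB'^{\otimes t}\to A^{\otimes t}\otimes\cO_Y$ is injective, because $Y$ is integral and the map is injective at the generic point. So for $g\in\fa$, the section $g\cdot1^{\otimes t}$ of $\cB'^{\otimes t}$ lies in $\cB^{\otimes t}$. Applying $\mu^{\otimes t}$ gives $g\mu(1)^t\in(\xi^t)$. As $\mu(1)$ is a unit modulo $\xi^t$, the claim follows. In particular,
\begin{equation}\label{eqn:deep}
\fa^{[Q]}\cO_Y\subseteq\cJ^{tQ}\subseteq\cJ^N.
\end{equation}

\emph{Step 3: with $X=A^{\otimes q}$, every cycle in $\fa^{[Q]}X$ is a boundary.} Let $X_Y=X\otimes\cO_Y$. Locally, $\xi\cdot1$ is a boundary, so $\xi$ acts null-homotopically on $X_Y$. Each inclusion $\cJ^{i+1}X_Y\to\cJ^iX_Y$ is locally isomorphic to multiplication by $\xi$ on $X_Y$, and is therefore zero on homology sheaves.

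Compute hypercohomology $\mathbb H$ with the alternating \v Cech complex of a finite affine cover of $Y$. The filtration by \v Cech degree is finite, and its $j$-th quotient is a subquotient of $H^j$ of the homology sheaf. So each of the above inclusions raises this filtration by one. The fibers of $Y\to\operatorname{Spec}P$ have dimension at most $N-1$, so $H^j$ vanishes on coherent sheaves for $j\geq N$ \cite[III.11.2]{hartshorne}. It follows that $\mathbb H(\cJ^NX_Y)\to\mathbb H(X_Y)$ is zero. By \eqref{eqn:deep}, the class of a cycle in $\fa^{[Q]}X$ lies in the kernel of
\[
H(X)\longrightarrow\mathbb H(X_Y)=H\bigl(X\otimes R\Gamma(Y,\cO_Y)\bigr).
\]

Regular rings of characteristic $p$ are derived splinters: for any proper surjection $Y\to\operatorname{Spec}P$, the map $P\to R\Gamma(Y,\cO_Y)$ has a left inverse in the derived category (\cite[Theorem~1.4]{bhatt}, together with \cite{hochster}). By Lemma~\ref{lem:basic}(a), the displayed map is injective. This completes Step 3.

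Thus $H(X)$ injects into $H(X/\fa^{[Q]}X)$, and
\[
\hh(X)\leq\rank(X)\,\ell(P/\fa^{[Q]})=(4r^2)^q\,Q^N\ell(P/\fa).
\]
Now apply \eqref{eqn:colength}.
\end{proof}

\section{Proof of Main Results}

We start with a more precise form of Theorem~\ref{thm:main}(a).

\begin{prop}\label{prop:height}
Let $E$ be a matrix factorization of rank $r$ over a regular ring of characteristic $p>0$. If $J$ has a minimal prime of height $N$, then $2r\geq p^{\sqrt N/(2p+2)}$.
\end{prop}

\begin{proof}
We may assume that $N\geq1$. Localize at the minimal prime, complete, and extend the coefficient field to its algebraic closure. We are then in the setting of Propositions~\ref{prop:lower} and~\ref{prop:upper}. Let $Q$ be the power of $p$ with $\sqrt N/p<Q\leq\sqrt N$, and set $q=pQ$ and $t=\lceil N/Q\rceil$. Combining the two propositions and cancelling $Q^N\ell(P/J)$ gives
\[
p^N\leq(2r)^{2(q+t-1)}.
\]
Since $pu+1/u\leq p+1$ for $1/p\leq u\leq1$, we have $q+t-1\leq pQ+N/Q\leq(p+1)\sqrt N$.
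\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \S\ref{sec:notation}, $J$ is a proper ideal of height at least $c:=c(f)$. So (a) follows from Proposition~\ref{prop:height}.

For (b), restrict to the subspace $V$ of Lemma~\ref{lem:restrict} and complete at the origin. The restricted factorization is still reduced, so $0<\ell(P/J)<\infty$. Proposition~\ref{prop:lower} and Lemma~\ref{lem:basic}(b) give
\[
q^c\leq\hh(A^{\otimes q})\leq(2r)^{2q}(d/2)^c.
\]
Hence $(2r)^{2q}\geq(2q/d)^c\geq2^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(a) If $f=gh$ with $g,h$ of positive degree, then $V(g,h)\subseteq\Sigma_s(f)$. Since $N(d,s)>2$, the form $f$ is therefore irreducible. Take a reduced graded factorization of rank $r$, and let $\rho=\rank\coker\phi$. It suffices to show that $\rho\geq2^{s-1}$, since the same bound for $\coker\psi$ then gives $r\geq2^s$.

First suppose that some point $x\in V(J)$ lies outside $\Sigma_s(f)$. At $x$, the factorization has a reduced summand of some rank $r'\geq1$. The linear terms of that summand factor the quadratic term of $f$ at $x$, whose polar form has rank $m\geq2s+1$. Restrict these linear terms to an $m$-dimensional subspace on which the polar form is nondegenerate. As in \cite{beh}, they make $k^{r'}$ a module over the even Clifford algebra. The simple modules of this algebra have dimension $2^{\lfloor(m-1)/2\rfloor}$, so $r'\geq2^s$. Now $\det\phi$ vanishes at $x$ to order at least $r'$, while $f^\rho$ vanishes to order exactly $2\rho$. Thus $\rho\geq2^{s-1}$.

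Otherwise $V(J)\subseteq\Sigma_s(f)$, so the proper ideal $J$ has height at least $N(d,s)$. There are two cases.

Suppose that $N(d,s)=2^s+1$. We use Bruns's theorem \cite{bruns}: if an $r\times r$ matrix over a noetherian ring has $I_{\tau+1}=0$ and $I_\tau$ proper, where $I_\tau$ is its ideal of $\tau\times\tau$ minors, then $I_\tau$ has height at most $2(r-\tau)+1$. Apply this to $\phi$ over $S/f$ with $\tau=r-\rho$. The zero locus of $I_\tau$ in $V(f)$ is contained in $V(J)$, because $\coker\phi$ is locally free of rank $\rho$ away from $V(J)$. Hence $2^s+1\leq2\rho+2$, and so $\rho\geq2^{s-1}$.

In the remaining case, $k$ has characteristic $p$ and Proposition~\ref{prop:height} gives $2r\geq2^sd$. Then $\rho\geq2^{s-1}$ by \eqref{eqn:rho}.

(b) Fix $x\in\PP^n$ and an affine chart containing it. As the $g_i,h_i$ vary, their $1$-jets at $x$ are arbitrary. Consider two conditions on these jets:
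\begin{enumerate}[(i)]
\item all $2s+2$ values vanish, and the $2s+2$ differentials are linearly dependent;
\item some value is nonzero, and $f(x)=0$ and $df(x)=0$.
\end{enumerate}
Condition (i) has codimension $(2s+2)+(n-2s-1)=n+1$. Condition (ii) is one equation on the values and $n$ independent linear equations on the differentials, so it also has codimension $n+1$. A general tuple therefore satisfies neither condition at any point of $\PP^n$.

It follows that at every nonzero singular point, the $g_i,h_i$ vanish and have independent differentials, so the Hessian has rank $2s+2$. Hence $\Sigma_s(f)\subseteq\{0\}$, and (a) applies. Conversely, the tensor product of the factorizations $(g_i,h_i)$ has rank $2^s$, and one of its two cokernels has rank at most $2^{s-1}$. Finally, $V(f)$ is singular wherever all the $g_i,h_i$ vanish, so $c(f)\leq2s+2$ and $e(f)\leq s-1$.
\end{proof}

For Theorem~\ref{thm:any} we need a lower bound that does not use Frobenius. Given a graded factorization with $F=\bigoplus S(-a_i)$ and $G=\bigoplus S(-a'_i)$, set $\beta_E(u):=\sum u^{a'_i}-\sum u^{a_i}$.

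\begin{prop}\label{prop:trace}
Let $E$ be a graded matrix factorization of rank $r$ of a form $f$ of degree $d\geq 2$. Let $q\neq\operatorname{char}k$ be an odd prime, let $1\leq j<q$, and let $\zeta=\exp(2\pi\sqrt{-1}\,j/d)$. Then
\[
(2r)^q\geq|\beta_E(\zeta)|\left(\frac{q}{\pi j}\right)^{c(f)}.
\]
\end{prop}

\begin{proof}
Set $c=c(f)$, and restrict to the subspace $V$ of Lemma~\ref{lem:restrict}. Let $\omega\in k$ be a primitive $q$-th root of unity. On $C=E^{\otimes q}$, let $\phi^{(i)}$ and $\psi^{(i)}$ act on the $i$-th factor, for $i\in\ZZ/q$, and put
\[
\Phi=\sum_i\phi^{(i)},\qquad\Psi=\sum_i\omega^i\psi^{(i)}.
\]
Then $(\Phi+\Psi)^2=\sum_i\omega^if=0$, so $C$ is a complex. It is the tensor product of the factorizations $(\phi,\omega^i\psi)$, one of which is $E$. By Lemma~\ref{lem:basic}(b),
\begin{equation}\label{eqn:Cupper}
\hh(C)\leq(2r)^q(d/2)^c.
\end{equation}

The cyclic shift $\sigma$ of the factors satisfies $\sigma\Phi\sigma^{-1}=\Phi$ and $\sigma\Psi\sigma^{-1}=\omega^{-1}\Psi$. Grade $C$ by triples $(m,l,a)\in\ZZ\times\ZZ\times\ZZ/q$, where $m$ is the internal degree, $l$ is the number of factors from $F$, and $\omega^a$ is the eigenvalue of $\sigma$. Then $\Phi$ has degree $(0,-1,0)$ and $\Psi$ has degree $(d,1,-1)$. Pass to the coarser grading by
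\[
(l,\ m+da,\ 2m-dl)\in\ZZ/2\times\ZZ/dq\times\ZZ.
\]
Now the differential is homogeneous of degree $(1,0,d)$, and each variable has degree $(0,1,2)$.

Let $\lambda=\exp(2\pi\sqrt{-1}\,j/(dq))\neq1$. For a finitely generated module $U$ with this grading, define
\[
\chi_U(u)=\sum_{\epsilon,w,v}(-1)^\epsilon\lambda^wu^v\dim_kU_{\epsilon,w,v}.
\]
By the syzygy theorem, this is a Laurent polynomial divided by $(1-\lambda u^2)^c$, so it has no pole at $u=1$. If $B\subseteq C$ denotes the boundaries, then $\chi_C=\chi_{H(C)}+(1-u^{-d})\chi_B$. Therefore $\hh(C)\geq|\chi_{H(C)}(1)|=|\chi_C(1)|$.

We compute $\chi_C(1)$ from the $q$-fold tensors of homogeneous basis elements of $E$. A nonconstant tuple generates a regular representation of $\langle\sigma\rangle$. This contributes $\pm\lambda^m\sum_{a\in\ZZ/q}\lambda^{da}=0$ to the numerator. A constant tuple $v^{\otimes q}$ is fixed by $\sigma$, because $q$ is odd, and it contributes $(-1)^{|v|}\lambda^{q\deg v}$. So $\chi_C(1)=\beta_E(\zeta)/(1-\lambda)^c$, and
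\[
\hh(C)\geq|\beta_E(\zeta)|\left(\frac{dq}{2\pi j}\right)^c.
\]
Comparing this with \eqref{eqn:Cupper} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
(a) We may grade $E$ so that $\beta_E(u)=r(1-u)$, and we have $r=d\rho$. Take $j=1$, so that $|\beta_E(\zeta)|=2r\sin(\pi/d)\geq4r/d$. Take $q=7$, unless $\operatorname{char}k=7$, in which case take $q=11$. In both cases $q/\pi>(9/8)^{q-1}$. Proposition~\ref{prop:trace} gives $(2r)^{q-1}\geq(2/d)(q/\pi)^{c(f)}$, and hence $2d\rho\geq d^{-1/6}(9/8)^{c(f)}$.

(b) By hypothesis, $\beta_E$ is nonzero in $\ZZ[u]/(u^d-1)$. By Parseval's identity, $|\beta_E(\zeta)|\geq1$ for some $d$-th root of unity $\zeta$. We have $\zeta\neq 1$ because $\beta_E(1)=0$, and after complex conjugation we may assume that $1\leq j\leq d/2$. Bertrand's postulate gives two primes between $4d$ and $16d$. Let $q$ be one that differs from $\operatorname{char}k$. Then $q/(\pi j)>2$, so $(2r)^{16d}\geq2^{c(f)}$.

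(c) Let $m=\lfloor(n+1)/3\rfloor$. Let $V$ be the $2m$-dimensional subspace defined by $z_{3i}+z_{3i+1}+z_{3i+2}=0$ for $0\leq i<m$ and by $z_j=0$ for $j\geq3m$. For $0\leq j<3m$, let $b_j$ be the restriction of $\partial f/\partial z_j$ to $V$.

For the Fermat cubic, $K(b)$ is the tensor product over $k$ of $m$ copies of the Koszul complex of $u^2,v^2,(u+v)^2$ over $k[u,v]$. Multiplication by $(u+v)^2$ has rank $1$ on the $4$-dimensional algebra $k[u,v]/(u^2,v^2)$. So each copy has homology of length $6$, and $\hh(K(b))=6^m$.

On an open set of cubics containing the Fermat cubic, the $2m$ forms $b_{3i},b_{3i+1}$ are a regular sequence. There, $H(K(b))$ is the Koszul homology of the other $m$ forms on a flat family of $4^m$-dimensional algebras. By semicontinuity, $\hh(K(b))\leq6^m$ for general $f$.

The $b_j$ act null-homotopically on $A|_V$ by Lemma~\ref{lem:restrict}, and $\hh(A|_V)\geq1$ because $E|_V$ is reduced. Lemma~\ref{lem:basic}(b) now gives $8^m\leq4r^2\,6^m$.
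\end{proof}

\begin{remark}\label{rmk:erman}
Theorem~\ref{thm:sharp}(a) implies \cite[Theorem~1.4]{erman}. Let $f=\sum_{i=0}^sg_ih_i$, and let $\Delta$ be the cone on which the differentials of the $g_i,h_i$ are dependent. Then $\Sigma_s(f)\subseteq\Delta$. By Ananyan and Hochster \cite{ah}, forms $g_i,h_i$ of large enough collective strength cut out a complete intersection $Z$ that is nonsingular in codimension $2^s$. The singular locus of $Z$ is $Z\cap\Delta$, so $\codim\Delta\geq2^s+1$.
\end{remark}

\begin{example}
Suppose that $d\geq3$ and that $d-1$ is nonzero in $k$. Let
\[
f=\sum_{i=0}^s x_i\left(y_{i,1}^{d-1}+\dots+y_{i,m}^{d-1}\right).
\]
Erman shows that $\mcm(f)=2^{s-1}$ for $m\gg0$. Here $\Delta$ has codimension $m$, so $m\geq N(d,s)$ is enough.
\end{example}

Applying Theorem~\ref{thm:main} and \eqref{eqn:rho} to modules of twisted global sections gives a splitting criterion in the direction of \cite[Conjecture B]{bgs}.

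\begin{cor}
Let $X\subseteq\PP^n$, with $n\geq3$, be a smooth hypersurface of degree $d\geq2$ in characteristic $p$, and let $q\geq d$ be a power of $p$. Then every arithmetically Cohen-Macaulay vector bundle on $X$ of rank less than
\[
\frac1{2d}\max\left\{p^{\sqrt{n+1}/(2p+2)},\ 2^{(n+1)/(2q)}\right\}
\]
is a direct sum of line bundles $\cO_X(a_i)$.
\end{cor}

Apart from the sharp constant, two gaps separate these results from Conjecture~\ref{conj:main}. The first is the square root in Theorem~\ref{thm:main}(a), which comes from the loss in Proposition~\ref{prop:upper}.

\begin{question}
For each prime $p$, is there a constant $C_p>1$ such that $2r\geq C_p^{\,c(f)}$ for all reduced matrix factorizations over all regular local rings of characteristic $p$?
\end{question}

The second is that Theorem~\ref{thm:main} degenerates as $p\to\infty$, while Proposition~\ref{prop:trace} says nothing when $u^d-1$ divides $\beta_E(u)$.

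\begin{question}
In characteristic $0$, does an exponential bound as in Theorem~\ref{thm:any}(b) hold without the hypothesis on generator degrees?
\end{question}

\end{document}
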